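\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title{Nested Search in Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I study nested search without its precedence constraint. Prizes sit at the terminal nodes of a tree and are arbitrary functions of independent signals along their paths. The agent may inspect the signals in any order. I construct a polynomial-time policy that earns, up to any $\varepsilon$, the fully adaptive optimum of an agent whose search costs are higher by a polylogarithmic factor. The policy repeatedly draws a shortlist of outcomes and checks it by a simple cost-sharing rule. As an application, I obtain an $O(\log^4 n)$-approximation for testing whether a tree of $n$ unreliable edges, of any depth, contains a working path. The standard guarantee for this problem is linear in $n$.
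\end{abstract}

\section{Introduction}

Zhang (2026) extends the search model of Weitzman (1979) by arranging the boxes in a tree. Each edge carries a costly signal, and a prize is determined by the signals on its path, so boxes that share edges have correlated prizes. An index policy is optimal, provided that the agent must inspect every path from the top down. Zhang leaves open what she should do when this ordering constraint is relaxed. I study the problem in which it is removed altogether.

The tree plays two roles in nested search. It records which alternatives share which attributes, and it dictates the order of inspection. In many applications only the first role is a feature of the environment:
\begin{enumerate}
\item Housing market: Houses share a street and a neighborhood. A buyer may nevertheless read listings first and investigate a neighborhood only after finding a house she likes there.
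\item R\&D: Several drug candidates rely on one manufacturing process. The firm may validate the process first, screen the candidates first, or screen a few and then decide.
\end{enumerate}
The freedom is valuable. The index policy can earn nothing while a freely ordered search is profitable at costs that are higher by a factor linear in the size of the tree (Section \ref{s51}). It also destroys the separability behind index theorems. Whether a shared attribute is worth inspecting depends on what has been learned about every box below it, and its outcome changes the prospects of all those boxes at once.

\paragraph{Results} The main result, Theorem \ref{main}, applies to every tree and to all prize functions with values in $[0,1]$. Let $N$ be the size of the table of partial signal histories, the table on which the top-down indexes are computed. I give a policy that runs in polynomial time and earns at least
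\[
\max_{\chi}\ \bigl\{\text{expected prize of }\chi-\alpha\cdot\text{expected cost of }\chi\bigr\}-\varepsilon ,
\]
where $\chi$ ranges over all adaptive policies and $\alpha$ is polylogarithmic in $N/\varepsilon$. No fraction of the prize is lost. In particular, the policy's loss from search frictions is at most $\alpha$ times the least possible loss, plus $\varepsilon$ (Corollary \ref{loss}).

The proof rests on a description of what search must cost. An agent who would have claimed a box under some realization of its signals must, when that realization is false, pay to discover that it is false. I minimize this refutation cost in hindsight, which gives a linear program. The key step shows that no policy costs much less than the program predicts, however it uses news about one box to guide its search of another (Lemma \ref{lower}). I then turn a solution of the program into a random shortlist (Lemma \ref{shortlist}) and show that the shortlist can be checked without hindsight (Lemma \ref{deposit}).

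In the application, every edge passes or fails, and the agent must determine whether some path passes entirely. Theorem \ref{testing} gives a policy whose expected cost is $O(\log^4 n)$ times the optimum, for arbitrary costs, probabilities and depth.

\paragraph{Literature review} Two lines of work are closest to this one, and the proofs borrow from a third.

\bigskip
\noindent\textit{Pandora's problem}

With top-down inspection, index policies are optimal by results of Weiss (1988), Keller and Oldale (2003), Boodaghians et al.\ (2020) and Zhang (2026). Once the agent has a choice of how to inspect, indexes fail (Doval, 2018) and exact optimization can be NP-hard (Fu et al., 2023). Chawla et al.\ (2024), Bowers et al.\ (2025) and Chawla et al.\ (2025) approximate the optimum under very general inspection technologies. Their alternatives are independent, which excludes shared attributes. Chawla et al.\ (2020) allow arbitrary correlation but compete with policies that follow a fixed order. My benchmark is the fully adaptive optimum.

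\bigskip
\noindent\textit{Sequential testing}

The application is a case of testing series-parallel systems, also known as evaluating and-or trees or read-once formulas; see \"Unl\"uyurt (2025). Efficient optimal policies are known for formulas of depth two and some special cases beyond (Boros and \"Unl\"uyurt, 2000; Greiner et al., 2006). Testing in order of cost is an $n$-approximation (Kaplan et al., 2005). The bound of Deshpande et al.\ (2016) is logarithmic in the number of minimal paths and cuts, but a tree can have exponentially many cuts. Happach et al.\ (2022) approximate the best fixed order within a factor of 8. Hellerstein et al.\ (2022) show, on trees of exactly the kind studied here, that fixed orders can be worse than adaptive policies by $n^{1-\gamma}$ for any $\gamma>0$. Blanc et al.\ (2021) give guarantees for policies that may err and therefore need not find a path. I know of no earlier subpolynomial guarantee for trees of unbounded depth.

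\bigskip
\noindent\textit{Methods}

My deposit rule adapts the cost-balancing strategies of Charikar et al.\ (2002) and Cicalese and Laber (2011). Charging an inspection cost to particular outcomes follows Kleinberg et al.\ (2016). The shortlist is a relative of the rounding of Garg et al.\ (2000), and its analysis is a second-moment argument as in Lyons (1992). The outer loops use the greedy and doubling arguments of Feige et al.\ (2004) and Im et al.\ (2016). The new ingredients are the relaxation, the proof that it bounds all adaptive policies, and a rounding that preserves its cost.

\paragraph{Outline} Section \ref{s2} sets up the model. Section \ref{s3} defines the policy and states its guarantee. Section \ref{s4} treats sequential testing, Section \ref{s5} discusses the scope of the results, and Section \ref{s6} concludes. Proofs are in the Appendix.

\section{Model}\label{s2}

\subsection{Tree structure}
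There is a rooted tree with $n\ge1$ edges, whose terminal nodes are boxes. Let $P_w$ be the set of edges from the root to node $w$. Edge $e$ carries a cost $c_e\ge0$ and a signal $X_e$ with a known distribution of finite support.

\begin{assumption}\label{ind}
The signals are mutually independent.
\end{assumption}

Box $\ell$ contains the prize $v^\ell(X_{P_\ell})\in[0,1]$. Each edge has a nonempty set $A_e$ of \emph{admissible} values, and a prize is zero unless all signals on its path are admissible. The functions $v^\ell$ are otherwise arbitrary. Since $A_e$ may be the whole support, admissibility is no restriction; it only shortens the description of attributes that can disqualify a box. The inadmissible values of an edge are merged into one. An edge is \emph{pass/fail} if $|A_e|=1$ and \emph{graded} otherwise.

A \emph{history} is a pair $u=(w,z)$ with $z\in\prod_{e\in P_w}A_e$. It is \emph{true} if $X_{P_w}=z$, an event of probability $\Pr(u)$. It is \emph{terminal} if $w$ is a box, and then $v(u)=v^w(z)$. A \emph{child} $u'$ of $u$ adds one edge and one admissible value, and $p(u')$ is the probability of that value.

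Let $N\ge n+1$ be the number of histories. The input lists them, together with the costs, probabilities and prizes. Let $\Delta$ be the largest number of graded edges on a path, so that $\Delta\le\log_2N$. If all edges are pass/fail, then $N=n+1$ and $\Delta=0$ at any depth.

\subsection{Search}
At each step the agent either stops or pays $c_e$ to observe $X_e$ for \emph{any} uninspected edge $e$. When she stops, she claims the best box whose edges have all been inspected, or takes an outside option of 0. I call what she would receive by stopping the \emph{incumbent}.

\subsection{Policy}
A policy $\chi$ may be adaptive and randomized. Let $G(\chi)$ be its expected prize and $C(\chi)$ its expected cost. Its payoff is $G(\chi)-C(\chi)$. The optimal payoff when all costs are multiplied by $\alpha$ is
\[
V(\alpha)=\max_\chi\ \{G(\chi)-\alpha C(\chi)\}.
\]

\subsection{Discussion of modeling choices}
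\paragraph{Independent signals} Zhang (2026) offers two readings of the signals, as attributes of the prize or as correlated forecasts of it. Assumption \ref{ind} fits the first. Prizes remain correlated through the attributes they share.

\paragraph{The benchmark} A payoff is a difference of two terms and can be close to zero even when both are large. I therefore measure a policy by the increase in search costs that would bring the optimal agent down to its payoff.

\section{Near-optimal policy}\label{s3}

Section \ref{s31} builds the policy, and Section \ref{s32} gives the steps of its analysis. Throughout, $\delta\in(0,1/8]$ and $L=\lceil\ln(N/\delta)\rceil\ge3$.

\subsection{Shortlist policy}\label{s31}

The policy works in rounds. Each round starts by simplifying the instance.

\begin{definition}[Preparation]\label{prep}
Mask each signal independently with probability $1/(2n)$, replacing it by a new inadmissible value $\bot$. Retain a terminal history if each of its edges costs at most 1 and it is true with probability at least $\delta/N$ under the masked signals. Let $\HH$ consist of the empty history, the retained terminal histories and their prefixes.
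\end{definition}

The agent masks a signal by tossing a coin and ignoring what she saw. Within a round, $X$ and all probabilities refer to the masked signals, and only edges on histories in $\HH$ are considered.

Let $m_e$ be a most likely value of $X_e$, and let $h_e=\Pr(X_e\ne m_e)\ge1/(2n)$. Define the \emph{surprise} and the \emph{price} of a value $s$ by
\[
\sigma_e(s)=\begin{cases}h_e,&s=m_e,\\ 1,&s\ne m_e,\end{cases}
\qquad\qquad
\rho_e(s)=\frac{c_e\,\sigma_e(s)}{h_e}.
\]
A value other than $m_e$ has probability at most $1/2$. Hence
\begin{equation}\label{basic}
h_e\le\sigma_e(s)\le2\Pr(X_e\ne s),\qquad \E\sigma_e(X_e)\le2h_e,\qquad \E\rho_e(X_e)\le2c_e,\qquad\rho_e\le2n.
\end{equation}
Moreover, every retained terminal history $u=(\ell,z)$ satisfies
\begin{equation}\label{hazard}
\sum_{e\in P_\ell}h_e\ \le\ \sum_{e\in P_\ell}\Pr(X_e\ne z_e)\ \le\ -\ln\Pr(u)\ \le\ L.
\end{equation}
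Inequality \eqref{hazard} takes the place of a bound on the depth of the tree.

For a realization $x$ and a history $u=(w,z)$, let $D(u,x)=\{e\in P_w:x_e\ne z_e\}$. These are the edges whose inspection would refute $u$.

\begin{definition}[Plan]
A plan is a vector $\theta\in[0,1]^{\HH}$ such that $\theta_u=\sum_{u'}p(u')\theta_{u'}$ for every non-terminal $u$, where $u'$ ranges over the children of $u$ in $\HH$. Its value is
\[
\Gamma(\theta)=\sum_{u\in\HH\ \mathrm{terminal}}\Pr(u)\,v(u)\,\theta_u .
\]
For any $\theta\in[0,1]^{\HH}$, the refutation cost is $R(\theta)=\E\,r(\theta,X)$, where
\begin{equation}\label{primal}
r(\theta,x)=\min_{a\ge0}\Bigl\{\sum_e\rho_e(x_e)a_e\ :\ \sum_{e\in D(u,x)}a_e\ge\theta_u\ \text{ for all }u\in\HH\text{ false at }x\Bigr\}.
\end{equation}
\end{definition}

One should read $\theta_u$ as the probability of claiming a box below $u$, given that $u$ is true. A plan says nothing about the order of inspection. By linear programming duality,
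\begin{equation}\label{dual}
r(\theta,x)=\max_{f\ge0}\Bigl\{\sum_{u\text{ false at }x}\theta_uf_u\ :\ \sum_{u:\,e\in D(u,x)}f_u\le\rho_e(x_e)\ \text{ for all }e\Bigr\}.
\end{equation}

\begin{definition}[Shortlist]\label{draw}
Given a plan $\theta$, assign thresholds to histories from the top down, independently of the signals. The empty history receives a threshold uniform on $(0,1)$. A history $u$ with threshold $\tau(u)$ is \emph{active} if $\tau(u)\le\theta_u$. For each edge $g$ leading down from the node of $u$, let $\tau(u,g)$ be a fresh uniform draw from $(0,\theta_u)$ if $u$ is active, and let $\tau(u,g)=\tau(u)$ otherwise. All children of $u$ through $g$ receive the threshold $\tau(u,g)$. The shortlist $S$ is the set of active terminal histories.
\end{definition}

Inherited thresholds put unlikely outcomes on the shortlist together, so that they can share the cost of common edges. Fresh draws keep the shortlist from containing many outcomes that would be true at once.

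\begin{definition}[Deposit rule]
Open an empty account for each edge and serve the members of $S$ one after another. While $u=(\ell,z)$ is served, deposit into the account of each uninspected $e\in P_\ell$ at rate $\sigma_e(z_e)$ per unit of time. Inspect an edge when its account reaches $c_e$, one edge at a time in case of ties. The service of $u$ ends as soon as $u$ is refuted or all its edges are inspected. Balances carry over to later members.
\end{definition}

A shared edge is thus inspected once the work done on its descendants justifies its cost. To choose the plan, put
\[
\mu=2(1+L)^2(\Delta+1)^2,\qquad\Psi(\theta)=\Gamma(\theta)-\mu R(\theta).
\]
Let $\widehat\Psi$ be obtained by replacing the expectation in $R$ with an average over a simulated sample, specified in Lemma \ref{sample}. Maximizing $\widehat\Psi$ over plans is a linear program of polynomial size.

A \emph{round} prepares the instance and solves this program. If the maximum is below $3\delta$, the round \emph{declines} and inspects nothing. Otherwise it draws a shortlist from a maximizer and applies the deposit rule.

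At any point of the search, with incumbent $y$, the \emph{residual instance at multiplier $\lambda$} has the same tree and admissible sets. Inspected edges have cost zero and a signal equal to the observed value. Other edges cost $\lambda c_e$. Prizes are $(v-y)^+$.

\begin{definition}[Shortlist policy]\label{policy}
Let $K=\lceil\log_2(1/\delta)\rceil$. The policy $\chi^*$ goes through phases $k=K,K-1,\dots,1$. In phase $k$ it runs rounds on the current residual instance at multiplier $2^k$ until one declines. It stops after phase 1, or once $\lceil(1+L)/\delta^2\rceil$ rounds have been carried out.
\end{definition}

\begin{theorem}\label{main}
Let $\varepsilon\in(0,1/2)$ and $\delta=\varepsilon/15$. The shortlist policy runs in time polynomial in the input size and $1/\varepsilon$, and
\[
G(\chi^*)-C(\chi^*)\ \ge\ V(\alpha)-\varepsilon,
\qquad
\alpha=O\Bigl((\Delta+1)^2\,\log^4\frac N\varepsilon\,\log\frac1\varepsilon\Bigr).
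\]
In particular, $\alpha=O(\log^7(N/\varepsilon))$ on every instance.\footnote{Drawing a uniform random number counts as one step.}
\end{theorem}

Define the \emph{loss} of a policy as $\E[\max_\ell v^\ell]$ minus its payoff. The loss is the sum of the forgone prize and the search cost, both nonnegative. The theorem therefore gives a multiplicative guarantee.

\begin{corollary}\label{loss}
The loss of $\chi^*$ is at most $\alpha$ times the loss of an optimal policy, plus $\varepsilon$.
\end{corollary}

\subsection{Near-optimality of the shortlist policy}\label{s32}

The first step shows that plans account for everything an adaptive policy can do.

\begin{lemma}\label{lower}
For every policy $\chi$ on an instance, there is a plan $\theta$ of the prepared instance with
\[
\Gamma(\theta)\ge\tfrac12\bigl(G(\chi)-C(\chi)\bigr)-\delta,\qquad R(\theta)\le200L^2\,C(\chi)+e^{-6L}.
\]
\end{lemma}

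The difficulty is that $\chi$ pursues a history with probability $\theta_u$ only on average. It may do so precisely when other histories are also promising and can share the cost. To bound this advantage, I take an optimal solution of \eqref{dual} and replace each coordinate by its conditional expectation given the signals on its own path. The averaged coordinate is independent of whether $\chi$ would pursue the history. Averaging can violate the constraints of \eqref{dual}, but on a tree the violation rarely exceeds a factor $O(L^2)$.

The next two steps turn a plan into a search. Write $\one_S$ for the indicator vector of $S$.

\begin{lemma}\label{shortlist}
Let $S$ be drawn from a plan $\theta$. Then
\begin{enumerate}
\item[(a)] $\E_S\,R(\one_S)\le(\Delta+1)^2R(\theta)$;
\item[(b)] the best prize among the true members of $S$, taken as zero if there is none, has expectation at least $(\Gamma(\theta)-\delta)/(1+L)$.
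\end{enumerate}
\end{lemma}

\begin{lemma}\label{deposit}
For every set $S$ of retained terminal histories, the deposit rule fully inspects every true member of $S$, at expected cost at most $2(1+L)R(\one_S)$.
\end{lemma}

A single sample, drawn before the search, serves all rounds.

\begin{lemma}\label{sample}
For a sample of size polynomial in $N$ and $1/\delta$, with probability at least $1-\delta/(n+1)$ we have $|\widehat\Psi(\theta)-\Psi(\theta)|\le\delta$ for every plan of every residual instance at multipliers $2,\dots,2^K$.
\end{lemma}

Call such a sample \emph{accurate}. The lemmas show that a round either searches profitably or certifies that no search is very profitable.

\begin{proposition}\label{round}
Let $\beta=1+400\mu L^2$, and suppose the sample is accurate. On any residual instance, a round that does not decline has $G-C\ge\delta/(1+L)$. If the round declines, every policy on that instance has $G\le\beta C+12\delta$.
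\end{proposition}

The decreasing multipliers make the agent undertake the most cost-effective searches first. Summing over the phases gives Theorem \ref{main} with $\alpha=K\beta$.

\section{Application: sequential testing of a tree}\label{s4}

\subsection{Setup}
Let $n\ge2$. Each edge passes independently with probability in $(0,1)$ and has cost $c_e>0$. A box \emph{works} if all edges on its path pass. The agent must determine whether some box works. She can finish only by finding a working box, or by \emph{blocking} every box, that is, by finding a failed edge on every path. Let $\mathrm{OPT}$ be the least expected cost of doing so. This is the evaluation problem for read-once formulas in which each AND gate has at most one input that is not a variable.

\subsection{Testing policy}
The policy makes attempts with a doubling budget. An attempt looks for a working box by Theorem \ref{main} and tries to block all boxes by a variant of the deposit rule.

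\begin{lemma}\label{attempt}
For every $B>0$ and every state of the search, there is a polynomial-time attempt whose cost is always $O(B\log^4n)$. If some policy finishes from this state at cost at most $B$ with probability at least $1/2$, the attempt finishes with probability at least $1/16$.
\end{lemma}

\begin{theorem}\label{testing}
There is a randomized polynomial-time policy that always determines whether some box works and has expected cost $O(\log^4n)\cdot\mathrm{OPT}$.
\end{theorem}

\section{Discussion}\label{s5}

\subsection{Simple orders}\label{s51}
Neither direction of inspection has a comparable guarantee, even with two levels and prizes in $\{0,1\}$.

Take $k\ge4$ paths of two edges. Each upper edge surely passes and costs $2/k$. Each lower edge is free and passes with probability $1/k$. A top-down agent pays $2/k$ for each chance of $1/k$, so the index policy earns zero. Inspecting the lower edges first shows that $V(k/4)\ge(1-1/e)/2$.

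Now take $k$ upper edges of cost $4/k^2$, each above $k$ lower edges of cost $2/k^2$, and let every edge pass with probability $1/k$. An agent who inspects an upper edge only after finding a passing edge below it pays $2/k^2$ for each chance of $1/k^2$, and cannot profit. Inspecting all upper edges, and then the children of one that passes, finds a prize with probability at least $(1-1/e)^2$ at cost at most $6/k$.

\subsection{Limits of the result}
The policy is approximately optimal only. I have not minimized the exponents, and I prove no lower bound on $\alpha$, so a constant factor may be attainable. The running time refers to tabulated prizes; a prize given by a formula in many graded signals can have an exponentially large table. Finally, Lemma \ref{lower} uses both independence and the fact that two paths never meet again after they separate. It does not cover correlated signals or general series-parallel systems.

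\section{Conclusion}\label{s6}
Nested search with independent attributes remains tractable without its ordering constraint, up to a polylogarithmic factor in costs. The problem separates into two parts. A linear program decides which outcomes to look for, and a cost-sharing rule decides the order of inspection. Extending this separation to optional inspection, and to attributes shared in ways that do not form a tree, remains open.

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Blanc, G., J. Lange and L.-Y. Tan (2021). Query strategies for priced information, revisited. \emph{SODA}.

Boodaghians, S., F. Fusco, P. Lazos and S. Leonardi (2020). Pandora's box problem with order constraints. \emph{EC}.

Boros, E. and T. \"Unl\"uyurt (2000). Sequential testing of series-parallel systems of small depth. In \emph{Computing Tools for Modeling, Optimization and Simulation}.

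Bowers, R., E. Lindgren and B. Waggoner (2025). Combinatorial Markov search. arXiv:2502.08976.

Charikar, M., R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan and A. Sahai (2002). Query strategies for priced information. \emph{Journal of Computer and System Sciences} 64.

Chawla, S., D. Christou and T. Dang (2025). Commitment gap via correlation gap. arXiv:2508.20246.

Chawla, S., D. Christou, A. Harlev and Z. Scully (2024). Combinatorial selection with costly information. arXiv:2412.03860.

Chawla, S., E. Gergatsouli, Y. Teng, C. Tzamos and R. Zhang (2020). Pandora's box with correlations: Learning and approximation. \emph{FOCS}.

Cicalese, F. and E. Laber (2011). On the competitive ratio of evaluating priced functions. \emph{Journal of the ACM} 58.

Deshpande, A., L. Hellerstein and D. Kletenik (2016). Approximation algorithms for stochastic submodular set cover with applications to Boolean function evaluation and min-knapsack. \emph{ACM Transactions on Algorithms} 12.

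Doval, L. (2018). Whether or not to open Pandora's box. \emph{Journal of Economic Theory} 175.

Feige, U., L. Lov\'asz and P. Tetali (2004). Approximating min sum set cover. \emph{Algorithmica} 40.

Fu, H., J. Li and D. Liu (2023). Pandora box problem with nonobligatory inspection: Hardness and approximation scheme. \emph{STOC}.

Garg, N., G. Konjevod and R. Ravi (2000). A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{Journal of Algorithms} 37.

Greiner, R., R. Hayward, M. Jankowska and M. Molloy (2006). Finding optimal satisficing strategies for and-or trees. \emph{Artificial Intelligence} 170.

Happach, F., L. Hellerstein and T. Lidbetter (2022). A general framework for approximating min sum ordering problems. \emph{INFORMS Journal on Computing} 34.

Hellerstein, L., D. Kletenik, N. Liu and R. T. Witter (2022). Adaptivity gaps for the stochastic Boolean function evaluation problem. arXiv:2208.03810.

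Im, S., V. Nagarajan and R. van der Zwaan (2016). Minimum latency submodular cover. \emph{ACM Transactions on Algorithms} 13.

Kaplan, H., E. Kushilevitz and Y. Mansour (2005). Learning with attribute costs. \emph{STOC}.

Keller, G. and A. Oldale (2003). Branching bandits: A sequential search process with correlated pay-offs. \emph{Journal of Economic Theory} 113.

Kleinberg, R., B. Waggoner and E. G. Weyl (2016). Descending price optimally coordinates search. \emph{EC}.

Lyons, R. (1992). Random walks, capacity and percolation on trees. \emph{Annals of Probability} 20.

\"Unl\"uyurt, T. (2025). Sequential testing problem: A follow-up review. arXiv:2511.15742.

Weiss, G. (1988). Branching bandit processes. \emph{Probability in the Engineering and Informational Sciences} 2.

Weitzman, M. L. (1979). Optimal search for the best alternative. \emph{Econometrica} 47.

Zhang, Y. (2026). Nested search. arXiv:2602.03720.

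\endgroup

\appendix
\section*{Appendix}

\noindent\textbf{Proof of Lemma \ref{lower}:} The proof uses the following tail bound on the prepared tree.

\begin{lemma}\label{tail}
Fix a node $o$. For each node $w$ at or below $o$, let $\mathcal F_w$ be generated by the signals between $o$ and $w$, and let $Y_w\ge0$ be $\mathcal F_w$-measurable. Let $Z_w$ be the sum of $Y_{w'}$ over all $w'$ at or below $w$. If $\E[Z_w\mid\mathcal F_w]\le1$ for all $w$, then $\E(Z_o-100L^2)^+\le3e^{-7L}$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{tail}:} Let $d_w$ be the sum of $\sigma_g(X_g)$ over the edges $g$ between $o$ and $w$. Since $e^t\le1+2t$ on $[0,1]$, \eqref{basic} and \eqref{hazard} give $\E e^{d_w}\le\prod_g(1+4h_g)\le e^{4L}$. Hence $\Pr(d_w>12L)\le e^{-8L}$.

Replace each $Y_w$ by $Y_w\one[d_w\le12L]$. This preserves the hypothesis. Because $Y_w\le1$, it lowers $Z_o$ by at most $Ne^{-8L}$ in expectation. For the truncated variables, put $M_w=\E[Z_w\mid\mathcal F_w]$ and $\lambda=1/(1+12L)$. I show by induction from the bottom that
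\begin{equation}\label{mgf}
\E[e^{\lambda Z_w}\mid\mathcal F_w]\le\exp\Bigl(\frac{M_w}{1+d_w}\Bigr).
\end{equation}

If $d_w>12L$, both sides equal 1. Otherwise condition on $\mathcal F_w$ and let $b=1+d_w$, so that $\lambda\le1/b$. Consider a child node $w'$ reached through edge $g$. Write $\sigma=\sigma_g(X_g)$ and $\xi=M_{w'}/(b+\sigma)$. Then $\xi\in[0,1]$ is a function of $X_g$.

The variables $\xi\one[X_g=m_g]$ and $\xi\one[X_g\ne m_g]$ are nonnegative with product zero, so their covariance is at most zero. Therefore
\[
\operatorname{Var}\xi\le h_g(1-h_g)\,\xi(m_g)^2+\E\bigl[\xi^2\one[X_g\ne m_g]\bigr]=\E[\sigma\xi^2].
\]
Using $e^t\le1+t+t^2$ for $t\le1$, and then $M_{w'}\le1$,
\[
\ln\E e^{\xi}\le\E\xi+\operatorname{Var}\xi\le\E[\xi(1+\sigma\xi)]\le\E\Bigl[M_{w'}\frac{b+2\sigma}{(b+\sigma)^2}\Bigr]\le\frac{\E M_{w'}}{b}.
\]
By the induction hypothesis, $\E[e^{\lambda Z_{w'}}\mid\mathcal F_w]\le\exp(\E[M_{w'}\mid\mathcal F_w]/b)$. Given $\mathcal F_w$, the variables $Z_{w'}$ of different children are independent. Multiplying their bounds and $e^{\lambda Y_w}\le e^{Y_w/b}$ gives \eqref{mgf}.

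At $o$ this yields $\E e^{\lambda Z_o}\le e$. Since $t^+\le e^{t-1}$ and $100L^2\lambda\ge8L$, the truncated sum satisfies $\E(Z_o-100L^2)^+\le(1+12L)e^{-8L}$. Finally, $N+1+12L\le3e^L$ because $N\le e^L/8$ and $L\ge3$. \qed

\bigskip
\noindent\textbf{Step 1: The plan.} Define a policy $\chi'$ for the masked signals. It runs $\chi$ and, whenever it sees $\bot$, gives $\chi$ an independent draw from the original distribution of that signal. It claims the history chosen by $\chi$ if that history is retained and none of its edges was masked. Otherwise it claims nothing.

The signals given to $\chi$ have the original distribution and are independent of the masking. So $\chi'$ has expected cost $C(\chi)$. Its prize falls short of that of $\chi$ for three reasons. First, $\chi$ may claim through an edge of cost above 1, which has probability at most $C(\chi)$. Second, the claimed path is masked somewhere with conditional probability at most $1/2$. Third, some history discarded as improbable is true with probability at most $\delta$. Thus the expected prize claimed by $\chi'$ is at least $(G(\chi)-C(\chi))/2-\delta$.

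Let $\theta_u$ be the probability that $\chi'$ claims $u$ or an extension of $u$, given that $u$ is true. At most one history is claimed, so $\theta$ is a plan, and $\Gamma(\theta)$ is the expected prize claimed by $\chi'$.

\noindent\textbf{Step 2: False histories must be refuted.} For $u=(w,z)$, let $\mathcal A_u$ be the event that $\chi'$ claims $u$ or an extension when the signals on $P_w$ are overwritten by $z$. This event depends only on the other signals and on the coins of $\chi'$. It is therefore independent of $X_{P_w}$ and has probability $\theta_u$.

On $\mathcal A_u$, the overwritten run inspects all of $P_w$. The actual run agrees with it until an edge of $D(u,X)$ is inspected. Hence, if $\mathcal A_u$ occurs and $u$ is false, the actual run inspects an edge of $D(u,X)$.

\noindent\textbf{Step 3: Averaging the dual.} Let $f(x)$ solve \eqref{dual}, with $f_u(x)=0$ when $u$ is true. For $u=(w,z)$, define
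\[
\bar f_u=\E[f_u(X)\mid X_{P_w}],\qquad \Lambda_e=\sum_{u:\,e\in D(u,X)}\bar f_u .
\]
Note that $\bar f_u=0$ when $u$ is true. Let $\mathbb I_e$ indicate that $\chi'$ inspects $e$. By Step 2,
\begin{equation}\label{charge}
R(\theta)=\sum_u\theta_u\,\E\bar f_u=\E\sum_u\one[\mathcal A_u]\,\bar f_u\le\E\sum_e\mathbb I_e\Lambda_e .
\end{equation}

\noindent\textbf{Step 4: Bounding $\Lambda_e$.} Fix $e$, let $o$ be its lower endpoint, and condition on $X_{P_o}$. This fixes $\rho=\rho_e(X_e)$ and the set $U$ of histories $u$ with $e\in D(u,X)$. If $\rho=0$, then $\Lambda_e=0$.

Otherwise let $Y_w$ be the sum of $\bar f_u/\rho$ over the histories in $U$ located at node $w$, so that $Z_o=\Lambda_e/\rho$. By the tower property, $\E[Z_w\mid X_{P_w}]$ is the conditional expectation of the sum of $f_u(X)/\rho$ over the histories in $U$ at or below $w$. This sum is at most 1 by the constraint for $e$ in \eqref{dual}. Lemma \ref{tail} applies, and \eqref{basic} gives
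\[
\E\bigl(\Lambda_e-100L^2\rho_e(X_e)\bigr)^+\le6c_e\,e^{-7L}.
\]
The decision to inspect $e$ is independent of $X_e$, so $\E[\mathbb I_e\rho_e(X_e)]\le2c_e\E\mathbb I_e$. Substituting in \eqref{charge} and using $c_e\le1$,
\[
R(\theta)\le200L^2C(\chi)+6ne^{-7L}\le200L^2C(\chi)+e^{-6L}.\eqno\qed
\]

\bigskip
\noindent\textbf{Proof of Lemma \ref{shortlist}:} If a threshold is uniform on $(0,1)$, it remains so after being redrawn from $(0,\theta_u)$ whenever it lies there. Hence every $\tau(u)$ and $\tau(u,g)$ is uniform on $(0,1)$. In particular, $\Pr(u\in S)=\theta_u$ for terminal $u$.

\noindent\textbf{Part (a):} Fix $x$ and an optimal solution $a$ of \eqref{primal}. Let $F$ be the set of pass/fail edges whose value in $x$ is inadmissible. Call an edge $g$ \emph{relevant} if it is graded or in $F$, and the values of $x$ strictly above $g$ form a history $u_g\in\HH$. A path has at most $\Delta+1$ relevant edges, since only its first edge in $F$ can be relevant. For relevant $g$, put $t_g=\tau(u_g,g)/(\Delta+1)$.

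For graded $e$, let $b_e=0$. For $e\in F$, let $b_e$ be the sum of $a_{e'}$ over the edges $e'\in F$ strictly above $e$. \emph{Select} an edge $e$ of either kind if $t_g\in(b_e,b_e+a_e]$ for some relevant $g$ at or above $e$. By a union bound, $e$ is selected with probability at most $(\Delta+1)^2a_e$.

Let $u=(\ell,z)\in S$ be false, and let $g$ be the highest edge of $D(u,x)$. Then $g$ is relevant. The threshold $\tau(u_g,g)$ passes unchanged along the prefixes of $u$ until it reaches an active one, say $u'$. Such a prefix exists because $u$ is active. Since $g\in D(u',x)\subseteq D(u,x)$,
\[
\sum_{e\in D(u,x)}a_e\ \ge\ \theta_{u'}\ \ge\ (\Delta+1)\,t_g .
\]
The set $D(u,x)$ consists of $F\cap P_\ell$ and at most $\Delta$ graded edges, all at or below $g$. So either one of these graded edges has $a_e\ge t_g$, or $\sum_{e\in F\cap P_\ell}a_e\ge t_g$. In both cases an edge of $D(u,x)$ is selected.

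The indicator of the selected edges is thus feasible for $r(\one_S,x)$. It follows that $\E_S\,r(\one_S,x)\le(\Delta+1)^2r(\theta,x)$. Taking expectations over $x$ proves (a).

\noindent\textbf{Part (b):} Let $\nu(u,t)$ be the expected number of true members of $S$ that equal or extend $u$, given that $u$ is true and $\tau(u)=t$. Uniformity of the thresholds and the plan equations give $\int_0^1\nu(u,t)\,dt=\theta_u$.

For a set $J$ of edges leading down from the node of $u$, let $\nu^J(u,t)$ count only extensions through $J$. Let $\theta_u^J$ be the sum of $p(u')\theta_{u'}$ over the children $u'$ through $J$. I claim that
\begin{equation}\label{side}
\nu(u,t)\le\frac{\theta_u}{t},\qquad \nu^J(u,t)\le\frac{\theta^J_u}{\max\{t,\theta_u\}} .
\end{equation}
The first bound is immediate for terminal $u$. Suppose it holds for the children of $u$. If $t>\theta_u$, the children inherit $t$, and $\nu^J(u,t)\le\theta_u^J/t$. If $t\le\theta_u$, then
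\[
\nu^J(u,t)=\frac1{\theta_u}\int_0^{\theta_u}\sum_{u'\text{ through }J}p(u')\,\nu(u',s)\,ds\le\frac{\theta_u^J}{\theta_u}.
\]
Taking $J$ to be all edges gives the first bound for $u$ and completes the induction.

Now fix a terminal history $u$ with $\Pr(u)\theta_u\ge\delta/N$, and let $u_0,\dots,u_j=u$ be its prefixes. Condition on $u$ being true and on the thresholds of $u_0,\dots,u_j$, which determine whether $u\in S$. Any other true member of $S$ extends some $u_i$ through an edge off the path of $u$. The signals and fresh draws on those branches are independent of the conditioning. By \eqref{side} and $1-s\le\ln(1/s)$, the expected number of other true members is at most
\[
\sum_{i=0}^{j-1}\Bigl(1-\frac{p(u_{i+1})\theta_{u_{i+1}}}{\theta_{u_i}}\Bigr)
\le\ln\frac{\theta_{u_0}}{\Pr(u)\theta_u}\le L .
\]

Let $Q$ be the number of true members of $S$. By Jensen's inequality, $\E[1/Q\mid u\text{ true},\,u\in S]\ge1/(1+L)$ for such $u$. The best prize is at least the average prize, so its expectation is at least
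\[
\sum_{u\text{ terminal}:\ \Pr(u)\theta_u\ge\delta/N}\frac{\Pr(u)\theta_u\,v(u)}{1+L}\ \ge\ \frac{\Gamma(\theta)-\delta}{1+L}.\eqno\qed
\]

\bigskip
\noindent\textbf{Proof of Lemma \ref{deposit}:} All rates are positive, so the rule terminates. A true member is never refuted and is therefore fully inspected.

Let $f_u$ be the time spent serving $u$ under realization $x$. An edge $e\in D(u,x)$ is uninspected throughout this time and receives deposits at rate $\sigma_e(z_e)$, where $z_e\ne x_e$. This rate is 1 if $x_e=m_e$ and is at least $h_e$ otherwise. The account never exceeds $c_e$, so
\[
\sum_{u:\,e\in D(u,x)}f_u\le\rho_e(x_e).
\]
By \eqref{dual}, the total time spent on false members is at most $r(\one_S,x)$.

Divide the run into segments between consecutive inspections. The member served in a segment, the total deposit rate $s$ and the length of the segment are determined by the signals already seen. By \eqref{basic} and \eqref{hazard}, $s\le2L$. Given those signals, the member $(\ell,z)$ is false with probability
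\[
1-\prod_{e\in P_\ell\text{ uninspected}}\Pr(X_e=z_e)\ \ge\ 1-e^{-s/2}\ \ge\ \frac{s}{2+s}\ \ge\ \frac{s}{2(1+L)} .
\]
Summing over segments, the expected total deposit is at most $2(1+L)$ times the expected time spent on false members. The cost of inspection is at most the total deposit. \qed

\bigskip
\noindent\textbf{Proof of Lemma \ref{sample}:} A sample point consists of an independent copy of the original signals and a masking pattern. For a given residual instance, overwrite the inspected edges with their observed values and then apply the mask. This gives a draw from the prepared residual instance.

There are at most $K(N+1)^n$ residual instances. In each, $0\le r(\theta,x)\le2n^2$ on $[0,1]^{\HH}$ by \eqref{basic}. Also $|r(\theta,x)-r(\theta',x)|\le2n^2\|\theta-\theta'\|_\infty$, as one sees by adding $\|\theta-\theta'\|_\infty$ to every $a_e$.

It therefore suffices to estimate $R$ within $\delta/(2\mu)$ on a grid of mesh $\delta/(8\mu n^2)$. The logarithm of the number of pairs of an instance and a grid point is polynomial in $N$ and $1/\delta$. Hoeffding's inequality and a union bound complete the proof. \qed

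\bigskip
\noindent\textbf{Proof of Proposition \ref{round}:} If the round does not decline, its plan has $\Psi(\theta)\ge2\delta$. By Lemmas \ref{shortlist} and \ref{deposit},
\[
G-C\ge\frac{\Gamma(\theta)-\delta}{1+L}-2(1+L)(\Delta+1)^2R(\theta)=\frac{\Psi(\theta)-\delta}{1+L}\ge\frac{\delta}{1+L}.
\]

If the round declines, every plan has $\Psi(\theta)<4\delta$. Since $\Delta+1\le2L$ and $L\ge3$, we have $\mu\le15L^4\le e^{3L}$, and so $\mu e^{-6L}\le\delta$. Applying Lemma \ref{lower} to any policy gives
\[
4\delta>\tfrac12(G-C)-200\mu L^2C-2\delta ,
\]
which rearranges to $G\le\beta C+12\delta$. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{main}:} The cap on the number of rounds and Lemma \ref{sample} give the running time. For the payoff, first fix an accurate sample and ignore the cap.

\noindent\textbf{Step 1:} Each round that is carried out raises the incumbent by at least $\delta/(1+L)$ in conditional expectation. The incumbent never exceeds 1, so the expected number of such rounds is at most $(1+L)/\delta$.

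Let $Y_k$ be the incumbent at the end of phase $k$, let $y_k=\E Y_k$, and put $y_{K+1}=0$. By Proposition \ref{round}, each round of phase $k$ raises the incumbent in expectation by at least $2^k$ times its expected cost. So the expected cost of the phase is at most $2^{-k}(y_k-y_{k+1})$, and the payoff is at least
\begin{equation}\label{abel}
y_1-\sum_{k=1}^K2^{-k}(y_k-y_{k+1})=\sum_{k=1}^K2^{-k}y_k .
\end{equation}

\noindent\textbf{Step 2:} Let $\chi$ be any policy, and let $Y_\chi$ be its prize on the same signals. At the end of phase $k$ the agent could run $\chi$ from its beginning, paying nothing for edges already inspected. This is a policy on the residual instance, with prize at least $(Y_\chi-Y_k)^+$. The last round of the phase declined. Applying Proposition \ref{round} and averaging over the state gives
\[
G(\chi)-y_k\le\E(Y_\chi-Y_k)^+\le2^k\beta\,C(\chi)+12\delta .
\]
By \eqref{abel} and $2^{-K}\le\delta$, the payoff is at least $G(\chi)-K\beta C(\chi)-13\delta$.

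\noindent\textbf{Step 3:} By Markov's inequality, the cap changes the run with probability at most $\delta$. When it does, it lowers the payoff by at most 1. The policy inspects only edges of cost at most 1, so its payoff is always at least $-n$. Inaccurate samples therefore lower the guarantee by at most $\delta$.

The total error is $15\delta=\varepsilon$, and $\alpha=K\beta=O((\Delta+1)^2L^4\log(1/\varepsilon))$. \qed

\bigskip
\noindent\textbf{Proof of Lemma \ref{attempt}:} Stop the assumed policy before its cost exceeds $B$, and call the result $\chi$. It either finds a working box with probability at least $1/4$, or blocks all boxes with probability at least $1/4$. The attempt has one part for each case. Both parts start from the given state and ignore what the other learns.

\noindent\textbf{Part 1:} Let $\alpha=O(\log^4n)$ be the factor in Theorem \ref{main} for $\varepsilon=1/32$, $N=n+1$ and $\Delta=0$. Run the shortlist policy from the current state, with prize 1 for a working box and costs $c_e/(32\alpha B)$. Abort it before its scaled cost exceeds 1, so that the true cost is at most $32\alpha B$.

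In the first case, the unaborted policy has payoff at least $1/4-1/32-1/32=3/16$. Its realized payoff is at most the indicator that it finds a working box at scaled cost at most 1. So this part finishes with probability at least $3/16$.

\noindent\textbf{Part 2:} Consider only uninspected edges and unblocked boxes. Let $q_e$ be the failure probability of $e$, and call $c_e/q_e$ its \emph{weight}. The decision to inspect an edge is independent of its outcome. Hence the failed edges inspected by $\chi$ have expected total weight $C(\chi)\le B$. In the second case, Markov's inequality shows that with probability at least $1/8$ some set of failed edges of total weight at most $8B$ blocks every box.

Inspect every edge of weight at most $B/n$, at total cost at most $B$. Divide the edges with weights in $(B/n,8B]$ into $\lceil\log_2 8n\rceil$ classes, so that weights within a class differ by a factor of at most 2. \emph{Keep} such an edge if the edges of its class strictly above it have total failure probability less than $\ln(16n)$. The kept edges on any path then satisfy $\sum q_e=O(\log^2n)$.

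If an edge in some class is not kept, the kept edges of its class above it have total failure probability at least $\ln(16n)$. They all pass with probability at most $1/(16n)$. If one of them fails, it can replace the edge in a blocking set at no more than twice the weight. Thus, with probability at least $1/8-1/16$, the boxes that remain unblocked are all blocked by a set $W$ of failed kept edges of total weight at most $16B$.

Now serve the unblocked boxes one after another. Deposit at rate $q_e$ into each uninspected kept edge of the current box, inspect an edge when its account reaches $c_e$, and move on when the box is blocked. Abort if total time exceeds $16B$, or if the current box is unblocked and has no uninspected kept edge. The cost is $O(B\log^2n)$.

If $W$ exists, then at every moment some uninspected edge of $W$ receives deposits. Each edge can do so for a time at most its weight. The procedure therefore blocks every box without aborting. \qed

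\bigskip
\noindent\textbf{Proof of Theorem \ref{testing}:} Let $B_k=2^k\min_ec_e$. In phase $k=0,1,\dots$, make 22 attempts with budget $B_k$, stopping as soon as the answer is known. Once $B_k\ge\sum_ec_e$, inspect all edges instead. The number of phases is polynomial in the input size.

Let $T$ be the random cost of an optimal policy on the same signals. Before an attempt in phase $k$, call the state \emph{bad} if $\Pr(T>B_k\mid\text{state})>1/2$. By Markov's inequality, the state is bad with probability at most $2\Pr(T>B_k)$. In any other state Lemma \ref{attempt} applies. So if the search is unfinished with probability $s$ before the attempt, it is unfinished afterwards with probability at most
\[
\tfrac{15}{16}\,s+\tfrac1{16}\cdot2\Pr(T>B_k).
\]

Let $s_k$ be the probability that phase $k$ begins. Since $(15/16)^{22}\le1/4$, we have $s_{k+1}\le s_k/4+2\Pr(T>B_k)$. The finite sum $\Sigma=\sum_kB_ks_k$ therefore satisfies
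\[
\Sigma\le B_0+\tfrac12\Sigma+4\sum_kB_k\Pr(T>B_k)\le B_0+\tfrac12\Sigma+8\,\E T .
\]
As $B_0\le\E T=\mathrm{OPT}$, it follows that $\Sigma\le18\,\mathrm{OPT}$. The expected cost of the policy is $O(\log^4n)\,\Sigma$. \qed

\end{document}
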